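# Translation-invariant quantum codes in three dimensions with distance $L^{2-\varepsilon}$

Claude

*Autonomous unpublished manuscript*

**Abstract.** A local stabilizer code on an $L\times L\times L$ lattice has distance $O(L^2)$. The known codes that reach this bound are not translation invariant. For translation-invariant codes, the best proved exponent was only slightly above 1. We show that the supremum of the achievable exponents is 2: for every $\varepsilon>0$ there is a translation-invariant qubit code with distance $\Omega(L^{2-\varepsilon})$, which encodes $\Theta(L)$ qubits when $L$ is a power of 2. The codes are Tillich–Zémor products taken over a polynomial ring. The same proof shows that the distance exponent of Haah's cubic code over $\mathbb F_p$ tends to 2 as $p\to\infty$. It also gives binary generalized bicycle codes with bounded check weight and distance $\Omega(n^{2/3-\varepsilon})$.

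## 1. Introduction

### Previous results

Consider an $[[n,k,d]]$ stabilizer code with local generators on $(\mathbb Z/L)^3$ and a bounded number of qudits per site. It satisfies $d=O(L^2)$ [BT] and $kd=O(L^3)$ [BPT]. Portnoy [Po] attained these bounds up to polylogarithmic factors. Lin, Wills and Hsieh [LWH] and Williamson and Baspin [WB] removed those factors; see also [Yu]. These constructions embed a good LDPC code of growing size in space, so they are not translation invariant.

Much less is known when one fixed rule is repeated at every site. Haah's cubic code has $d\ge L$ [H1]. Bravyi and Haah [BH] improved this to $d=\Omega(L^\gamma)$, where $\gamma=\log(w+1)/\log w$ for a sufficiently large constant $w$. To my knowledge this is the best previous bound for a translation-invariant code in three dimensions. Breuckmann and Eberhardt [BE] list the distance of the cubic code as an open problem. The gap between translation-invariant codes and optimal local codes is raised in both [LWH] and [WB].

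A related question concerns abelian two-block codes, which include the generalized bicycle codes [KP]. For bounded check weight, upper bounds on their distance appear in [WP, AG+, HAW], and [AG+] describes the true behaviour as unknown. The best lower bounds I know are of order $\sqrt n$, as for the toric code; see [AD+] for a recent account. The almost linear distance codes of [PK] use base matrices of growing size and are not two-block codes.

### New results

**Theorem 1.** For every prime $p$, including $p=2$, and every $\varepsilon\in(0,1)$, there is a translation-invariant CSS code on $\mathbb Z^3$ with the following properties. It has a fixed number of $p$-dimensional qudits per site, and each generator acts within a unit cube. On $(\mathbb Z/L)^3$, for every $L$,
$$k\ge2,\qquad d\ge 10^{-19}L^{2-\varepsilon}.$$
When $L$ is a power of $p$, $k=\Theta(L)$.

Thus translation-invariant codes meet both upper bounds, up to an arbitrarily small loss in the exponent.

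For large $p$, simple explicit codes with two qudits per site suffice. Section 2 recalls how two polynomials $f,g$ define a code.

**Theorem 2.** Let $p\ge5$ be prime, and consider either of the following codes over $\mathbb F_p$:

* the *weight-six code*, $f=x+z-2$ and $g=y-2z+1$;
* the *cubic code*, $f=x+y+z-3$ and $g=xy+yz+zx-3$.

There is an absolute constant $C$ such that on $(\mathbb Z/L)^3$, for every $L$, we have $k\ge2$ and
$$d\ge(\ln p)^{-C}\,L^{\,2-C\ln\ln p/\ln p}.$$
If $L$ is a power of $p$, then $k=2L$ and $k=4L-2$ respectively, and the weight-six code has $d\le L^{2-\ln(5/3)/\ln p}$.

Modulo 2, the second pair of polynomials defines Haah's original code.

**Theorem 3.** For every $\varepsilon>0$ there is an infinite family of binary generalized bicycle codes with bounded check weight, $k\ge2$ and $d=\Omega(n^{2/3-\varepsilon})$. Over $\mathbb F_p$ with $p\ge p_0(\varepsilon)$, the same bound holds as $D\to\infty$ for the weight-six family
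$$f=X^D+X-2,\qquad g=X^{D^2}-2X+1\qquad\text{in }\ \mathbb F_p[X]/(X^{D^3}-1).$$

The results are asymptotic, and the constants are very large. The unit cell in Theorem 1 depends on $\varepsilon$. I do not decide whether a single rule can achieve $\Omega(L^2)$, and I do not determine the exponent of the cubic code for $p=2$.

### Method

Tillich and Zémor [TZ] viewed the toric code as a product of two classical codes and then replaced the factors. We take their product over $F[z^{\pm1}]$, with two linear cellular automata as factors. Products over a group algebra are called lifted products [PK]. Codes of our particular shape are Yoshida's fractal spin liquids [Yo], and we use Haah's polynomial notation [H2].

As in [TZ], we show that a cycle with small support is a boundary. Here this is done one scale at a time, in the spirit of [BH]. There are two steps.

1. A sparse syndrome of total charge zero splits into small clusters, each of charge zero (Section 3). The proof adapts the Wronskian method of Brownawell–Masser [BM] and Voloch [Vo]. In small characteristic we vary the coefficients of the code instead of differentiating, an idea suggested by Flenner's restriction theorem [Fl].
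2. Splitting lets us remove a cycle from every region where it is sparser than a surface (Section 4). This is a cut-and-fill argument of the kind used for filling inequalities [Gr, We].

The proofs are self-contained.

## 2. The codes

### Two-block codes

Let $F$ be a finite field of characteristic $p$, let $G$ be a finite abelian group, and let $f,g\in F[G]$. The product over $F[G]$ of the two maps "multiply by $f$" and "multiply by $g$" is the complex
$$F[G]\xrightarrow{\ u\mapsto(gu,-fu)\ }F[G]^2\xrightarrow{\ \partial(a,b)=fa+gb\ }F[G].\tag{1}$$
Elements of $\ker\partial$ are *cycles*. Elements $(gu,-fu)$ are *boundaries*.

Let $a\mapsto\bar a$ invert group elements. The CSS code of (1) has length $2|G|$ and check matrices $H_X=(f\mid g)$ and $H_Z=(\bar g\mid-\bar f)$. It is a *generalized bicycle code* if $G$ is cyclic.

The weight-preserving map $(a,b)\mapsto(-\bar b,\bar a)$ takes $\ker H_Z$ onto $\ker H_X$. It also takes the row space of $H_X$ onto that of $H_Z$. Hence $d$ is the least weight of a cycle that is not a boundary, and
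$$k=2\dim_F F[G]/(f,g).\tag{2}$$

### Geometry

Fix an integer $r\ge1$, and let $R=F[x^{\pm1},y^{\pm1},z^{\pm1}]$. Place the monomial $x^iy^jz^l$ at the point $(i,j,l/r)$ of the lattice $\Gamma=\mathbb Z^2\times\frac1r\mathbb Z$. The *support* of a polynomial, or of a pair of polynomials, is the set of points where it has a nonzero coefficient.

All distances use the sup norm. The *cube* $Q(v,\rho)$ is the closed ball with centre $v$ and radius $\rho$.

For a finite-index subgroup $\Lambda\subset\Gamma$ we take $G=\Gamma/\Lambda$, viewed inside the torus $\mathbb R^3/\Lambda$ with its quotient metric. We write $L$ for the length of a shortest nonzero vector of $\Lambda$. Ordinary periodic boundary conditions correspond to $\Lambda=L\mathbb Z^3$.

### Charges

A pair $\alpha,\beta\in F[z]$ is *admissible* if both have degree $r$ and $z\alpha\beta$ has $2r+1$ distinct roots in $F$. Its *charge map* is the ring homomorphism
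$$\chi:R\to F(z),\qquad \chi(a)=a(\alpha(z),\beta(z),z).$$
We study two kinds of code.

* **Product codes.** Take one admissible pair with $\alpha(1)=\beta(1)=1$, and put $f=x-\alpha(z)$ and $g=y-\beta(z)$. The weight-six code is the case $\alpha=2-z$, $\beta=2z-1$.
* **The cubic code.** Take $p\ge5$, $r=1$ and $F=\mathbb F_p(\omega)$, where $\omega$ is a primitive cube root of unity. We associate two admissible pairs with this code: $(1+\omega(z-1),\,1+\omega^2(z-1))$ and the same pair reversed. Extending scalars preserves $k$, and a non-boundary remains a non-boundary. A lower bound on $d$ over $F$ therefore holds over $\mathbb F_p$ too.

In both cases $f$ and $g$ are supported in $[0,1]^3$, so $\partial$ moves supports by at most 1. Both vanish at $(1,1,1)$, so $k\ge2$ by (2).

Call $a\in R$ *neutral* if $\chi(a)=0$ for each pair associated with the code.

**Lemma 4.** For either kind of code, the following hold over $R$.

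1. $\partial c$ is neutral for every $c\in R^2$.
2. Every cycle in $R^2$ is a boundary.
3. If $a$ is neutral and supported in $Q(v,\rho)$, then $a=\partial e$ for some $e$ supported in $Q(v,7\rho)$.

*Proof.* Part 1 holds because the charge maps kill $f$ and $g$. Part 2 holds because $f$ is prime in $R$ and does not divide $g$.

For part 3, assume $a\neq0$. Translate so that the coordinatewise minimum of its support is the origin. This point lies in $Q(v,\rho)$. Give $x,y$ degree 1 and $z$ degree $1/r$. Then $a$ is a polynomial of degree at most $6\rho$. It suffices to find a pair of polynomials $e$ of degree at most $6\rho$.

For a product code, divide by $x-\alpha$ and then by $y-\beta$. Neither division raises the degree, and the remainder is $\chi(a)=0$.

For the cubic code, put $U=(y-1)-\omega(z-1)$ and $V=(y-1)-\omega^2(z-1)$. Direct expansion gives
$$g-(y+z)f=-UV.\tag{3}$$
Division by $f$ gives $a=fu+a_0(y,z)$, with $u$ and $a_0$ of degree at most $6\rho$. By neutrality, $U$ and $V$ both divide $a_0$. So $a_0=-UVu'$ with $\deg u'\le6\rho-2$. Take $e=(u-(y+z)u',\,u')$. ∎

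## 3. Sparse neutral sums split

In this section $(\alpha,\beta)$ is an admissible pair over a field $F$ of characteristic $p$. The field may be infinite unless stated otherwise.

Let $A=F[z,(z\alpha\beta)^{-1}]$. For nonzero $h\in A$, define
$$\nu_1(h)=\min_{\alpha(\zeta)=0}\operatorname{ord}_\zeta h,\qquad \nu_2(h)=\min_{\beta(\zeta)=0}\operatorname{ord}_\zeta h,\qquad \nu_3(h)=\frac{\operatorname{ord}_0h}{r},\qquad \nu_4(h)=-\frac{\deg h}{r}.$$
Here $\deg$ is the ordinary degree of the numerator minus that of the denominator. Put $\nu_j(0)=\infty$. Then
$$\nu_j(hh')\ge\nu_j(h)+\nu_j(h'),\qquad \nu_j(h+h')\ge\min(\nu_j(h),\nu_j(h')).$$
A nonzero $h\in A$ equals $\alpha^{\nu_1(h)}\beta^{\nu_2(h)}z^{r\nu_3(h)}$ times a polynomial. Comparing degrees gives
$$\nu_1(h)+\nu_2(h)+\nu_3(h)+\nu_4(h)\le0.\tag{4}$$

Let $\theta_1,\theta_2,\theta_3$ be the coordinate functions on $\mathbb R^3$, and put $\theta_4=-\theta_1-\theta_2-\theta_3$. Define the $F$-vector space
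$$A(v,\rho)=\{h\in A:\ \nu_j(h)\ge\theta_j(v)-\rho\ \text{ for }j=1,2,3,4\}.$$
The charge of the monomial at a point $u$ has $\nu_j=\theta_j(u)$ for all $j$. Therefore
$$\operatorname{supp}a\subset Q(v,\rho)\quad\Longrightarrow\quad\chi(a)\in A(v,3\rho).\tag{5}$$

### Clusters

A *configuration* is a list $(v_i,\rho_i)$, $1\le i\le s$, with $v_i\in\mathbb R^3$ and $\rho_i>0$. For a set $I$ of indices, put
$$\rho(I)=\sum_{i\in I}\rho_i,\qquad \operatorname{diam}I=\max_{i,i'\in I}\|v_i-v_{i'}\|.$$
Call $I$ *$K$-tight* if $\operatorname{diam}I\le K\rho(I)$. The *$K$-clusters* are the connected components of the hypergraph whose edges are the $K$-tight sets. They depend only on the configuration.

Every $K$-cluster $I$ satisfies
$$\operatorname{diam}I\le2K\rho(I).\tag{6}$$
To see this, join two indices of $I$ by a shortest chain of tight sets in which consecutive sets intersect. No index lies in three sets of the chain, since the chain could then be shortened. Adding the diameters of the sets gives (6).

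An *$(\ell,\ell')$-configuration* is one with all $\rho_i\ge\ell$, with $\sum_i\rho_i\le\ell'$, and with diameter at most $\ell'$.

**Definition.** The pair $(\alpha,\beta)$ has property $S_K(\ell,\ell')$ if the following holds for every $(\ell,\ell')$-configuration. Whenever $h_i\in A(v_i,\rho_i)$ and $\sum_ih_i=0$, we have $\sum_{i\in I}h_i=0$ for every $K$-cluster $I$.

The property remains true when $\ell'$ is decreased. We will establish it using the next lemma.

**Lemma 5.** Fix a configuration. Let $M$ be a matrix with $s$ columns, whose $i$-th column has entries in $A(v_i,2\rho_i)$. Suppose that its kernel over $F(z)$ is spanned by vectors in $F^s$ and contains $(1,\dots,1)$. Then the kernel contains the indicator vector of every 8-cluster.

*Proof.* The kernel is spanned by its nonzero vectors of inclusion-minimal support. We show that each such support $I$ is 8-tight. This suffices: restriction to a cluster then sends each spanning vector to itself or to zero, and so preserves the kernel.

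We may assume $|I|\ge2$. By minimality, the kernel vectors supported in $I$ form a line. By hypothesis, this line is spanned by some $c\in F^s$, and $c_i\ne0$ for all $i\in I$.

The columns in $I$ have rank $|I|-1$. Choose $|I|-1$ rows on which they still have this rank. Let $\Delta_i$ be the minor on these rows and the columns $I\setminus\{i\}$. By Cramer's rule, $\Delta_i=\pm c_i\Delta$ for a single nonzero $\Delta\in A$. Expanding $\Delta_i$ gives, for every $i\in I$ and every $j$,
$$\nu_j(\Delta)\ \ge\ \sum_{l\in I}\theta_j(v_l)-\theta_j(v_i)-2\rho(I).$$

Fix $i,i'\in I$ and $j_0\le3$. Use this inequality with $i'$ for $j=j_0$, and with $i$ for the other three values of $j$. Add the four inequalities. By (4) and $\sum_j\theta_j=0$,
$$0\ \ge\ \theta_{j_0}(v_i)-\theta_{j_0}(v_{i'})-8\rho(I).$$
Hence $\operatorname{diam}I\le8\rho(I)$. ∎

### Linear pairs in large characteristic

**Lemma 6.** Suppose $r=1$, $\ell\ge1$, $\ell'\le\ell^2$ and $10\ell'<p$. Then every admissible pair has property $S_8(\ell,\ell')$.

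*Proof.* Take an $(\ell,\ell')$-configuration and elements $h_i\in A(v_i,\rho_i)$ with sum zero. Let $M$ have entries $(d/dz)^th_i$ for $0\le t<s$. Its kernel contains $(1,\dots,1)$.

Differentiation lowers each $\nu_j$ by at most 1. Since $s\le\ell'/\ell\le\ell\le\rho_i$, column $i$ has entries in $A(v_i,2\rho_i)$.

Let $H$ be the $F$-span of the $h_i$, and let $m=\dim H$. Every $h\in H$ satisfies
$$\nu_j(h)\ge\theta_j(v_1)-2\ell'\quad(j\le3),\qquad \nu_4(h)\ge\theta_4(v_1)-4\ell'.$$
By (4), the degrees of the nonzero elements of $H$ lie in an interval of length $10\ell'<p$.

Choose a basis of $H$ with distinct degrees $d_1,\dots,d_m$ and leading coefficients 1. These degrees are distinct modulo $p$. Expand the Wronskian of this basis at infinity. The coefficient of $z^{\sum d_i-\binom m2}$ is $\prod_{i<i'}(d_{i'}-d_i)\ne0$. Thus $M$ has rank at least $m$.

The $F$-linear relations among the $h_i$ lie in $\ker M$ and form a space of dimension $s-m$. They therefore span $\ker M$. Apply Lemma 5 and read off the first row. ∎

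### Generic pairs in any characteristic

**Lemma 7.** Let $p$ be any prime, let $\kappa\ge1$ be an integer, and put $r=3\kappa^2$. Over some finite field of characteristic $p$, there is an admissible pair of degree $r$ with $\alpha(1)=\beta(1)=1$ that has property $S_8(1,\kappa)$.

*Proof.* We first prove the property over $E=\mathbb F_p(t_1,\dots,t_{2r})$, where the $t_l$ are indeterminates, for
$$\alpha=\prod_{l\le r}(1-t_lz),\qquad\beta=\prod_{l>r}(1-t_lz).$$

*Step 1: normalization.* Take a $(1,\kappa)$-configuration, so that $s\le\kappa$, and elements $h_i\in A(v_i,\rho_i)$ with sum zero.

For $m\in\mathbb Z^3$, multiplication by $\alpha^{m_1}\beta^{m_2}z^{rm_3}$ maps $A(v,\rho)$ onto $A(v+m,\rho)$. So we may assume that all $v_i$ lie in $[\kappa,3\kappa]^3$. Then
$$A(v_i,\rho_i)=\{h\in E[z]:\ \alpha^{m_{i1}}\beta^{m_{i2}}z^{m_{i3}}\text{ divides }h,\ \ \deg h\le m_{i4}\}.\tag{7}$$
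The $m_{ij}$ are nonnegative integers, determined by the configuration and bounded in terms of $\kappa$. In particular, $m_{i1},m_{i2}\le3\kappa$.

Clear denominators, so that $h_i\in\mathbb F_p[t_1,\dots,t_{2r},z]$. By Gauss's lemma, the divisibility in (7) holds in this ring.

Grade the ring by giving $z$ weight 1 and each $t_l$ weight $-1$. Then $\alpha$ and $\beta$ are homogeneous of weight 0, so each homogeneous component of $h_i$ lies in $A(v_i,\rho_i)$. We may treat the components separately. Assume therefore that all $h_i$ are homogeneous of the same weight.

*Step 2: a matrix with constant kernel.* For a set $T$ of the variables $t_l$, expand the vector $(h_1,\dots,h_s)$ in monomials in those variables. Let $M_T$ be the matrix whose rows are the coefficient vectors, and let $W_T$ be its row space over $E(z)$.

The entries of $M_T$ do not involve the variables in $T$. Each row sums to zero, and the entries of a row are homogeneous of a common weight. Also $(h_1,\dots,h_s)\in W_T$, and $W_T\subset W_{T'}$ whenever $T\subset T'$.

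Start with $T=\emptyset$. As long as adding some single variable increases $\dim W_T$, add it. The process ends with $|T|\le s\le\kappa$ and
$$W_T=W_{T\cup\{t_l\}}\quad\text{for every }l.$$
So, for each $l$, the space $W_T$ has a spanning set that does not involve $t_l$. Its reduced row echelon basis is unique, and hence involves none of the $t_l$. The entries of that basis therefore lie in $\mathbb F_p(z)$.

Each such entry is also a ratio of two minors of $M_T$ on the same rows, so it is homogeneous of weight 0. An element of $\mathbb F_p(z)$ of weight 0 is constant. Thus $W_T$, and with it $\ker M_T$, is spanned by vectors in $\mathbb F_p^s$.

*Step 3: splitting over $E$.* Each entry in column $i$ of $M_T$ has $z$-degree at most $m_{i4}$. It is divisible by the product of those factors of $\alpha^{m_{i1}}\beta^{m_{i2}}z^{m_{i3}}$ that involve no variable in $T$.

Multiply the whole matrix by $\prod_{t\in T}(1-tz)^{3\kappa}$. This restores the missing factors, leaves the kernel unchanged, and raises $z$-degrees by at most $3\kappa^2=r$. Column $i$ now has entries in $A(v_i,\rho_i+1)\subset A(v_i,2\rho_i)$.

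By Lemma 5, the indicator vector of each 8-cluster $I$ lies in $\ker M_T$. Since $(h_1,\dots,h_s)\in W_T$, we get $\sum_{i\in I}h_i=0$.

*Step 4: specialization.* After the translation in Step 1, there are only finitely many possibilities for $s$, the integers $m_{ij}$ and the partition into clusters.

For each possibility, consider two linear maps on $\bigoplus_iA(v_i,\rho_i)$. The map $\Sigma$ takes the total sum, and $\Sigma'$ lists the sums over the clusters. Use the bases $\alpha^{m_{i1}}\beta^{m_{i2}}z^{m_{i3}+j}$ in the source and powers of $z$ in the target. Both maps then have matrices over $\mathbb F_p[t_1,\dots,t_{2r}]$. By Step 3 they have the same kernel over $E$, and hence the same rank. Choose a nonzero minor of $\Sigma$ whose size is this rank.

Specialize the $t_l$ to distinct elements of $\overline{\mathbb F}_p\setminus\{0,1\}$ at which none of the finitely many chosen minors vanishes. These elements generate a finite field $F$. The specialized pair is admissible, and (7) holds for it with $F$ in place of $E$.

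After specialization, $\operatorname{rank}\Sigma\ge\operatorname{rank}\Sigma'$ and $\ker\Sigma'\subset\ker\Sigma$. The kernels are therefore equal, which is property $S_8(1,\kappa)$. Finally, divide $\alpha$ and $\beta$ by their values at 1. This does not change the spaces $A(v,\rho)$. ∎

### Passing to all scales

Lemmas 6 and 7 cover a bounded range of scales. The Frobenius map repeats that range at every power of $p$.

**Lemma 8.** Let $F$ be finite, let $\ell\ge1$, and let $q\ge1$ be a power of $p$. Then $S_8(\ell,2\ell')$ implies $S_{16}(q\ell,q\ell')$.

*Proof.* Every $h\in F(z)$ has a unique expansion
$$h=\sum_{t=0}^{q-1}z^t\,(h^{[t]})^q,\qquad h^{[t]}\in F(z),$$
and the maps $h\mapsto h^{[t]}$ are additive.

For nonzero $h\in A$, put $\mu=\alpha^{\lfloor\nu_1(h)/q\rfloor}\beta^{\lfloor\nu_2(h)/q\rfloor}z^{\lfloor r\nu_3(h)/q\rfloor}$. Then $u=h/\mu^q$ is a polynomial. We have $h^{[t]}=\mu\,u^{[t]}$, where $u^{[t]}$ is a polynomial of degree at most $(\deg u)/q$. Hence $h^{[t]}\in A$ and
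$$\nu_j(h^{[t]})\ge\nu_j(h)/q-1\qquad(j=1,2,3,4).$$

Now take a $(q\ell,q\ell')$-configuration and elements $h_i\in A(v_i,\rho_i)$ with sum zero. Since $\rho_i\ge q$, we have $h_i^{[t]}\in A(v_i/q,\,2\rho_i/q)$. Also $\sum_ih_i^{[t]}=0$ for each $t$.

The list $(v_i/q,\,2\rho_i/q)$ is an $(\ell,2\ell')$-configuration. Its 8-clusters are exactly the 16-clusters of the original configuration. For each such cluster $I$, the hypothesis gives $\sum_{i\in I}h_i^{[t]}=0$ for all $t$. Therefore $\sum_{i\in I}h_i=0$. ∎

## 4. Removing a cycle from sparse regions

Fix one of the codes of Section 2 on $\Gamma/\Lambda$. Fix a nonzero class $\xi$ of cycles modulo boundaries. For $\ell\ge1$, define
$$\Psi(\ell)=\ell^2\cdot\min\{N:\ \text{some cycle in }\xi\text{ is supported in }N\text{ cubes of radius }\ell\}.$$
Every cycle in $\xi$ has weight at least $\Psi(1)$. It is also immediate that
$$\lambda^2\ \le\ \Psi(\lambda)\ \le\ (\lambda/\ell)^2\,\Psi(\ell)\qquad(\lambda\ge\ell).\tag{8}$$
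Splitting replaces the factor $(\lambda/\ell)^2$ by an absolute constant.

**Proposition 9.** Let $1\le\ell\le\lambda\le L/30$. Suppose that each pair associated with the code has property $S_{16}(\ell,8\lambda)$. Then
$$\Psi(\lambda)\le C_1\Psi(\ell),\qquad C_1=10^{16}.$$

*Proof.* Put $B=13^3$, $\delta=10^{-12}$ and $\eta=\lambda/(2B)$. Since $L\ge30\lambda$, every cube of radius $7\lambda$ in the torus lifts isometrically to $\mathbb R^3$.

Choose a maximal set $\mathcal N$ of points of the torus with pairwise distances greater than $\lambda$. The cubes $Q(w,\lambda)$, for $w\in\mathcal N$, cover the torus. By comparing volumes, a cube of radius $6\lambda$ contains at most $B$ points of $\mathcal N$.

We maintain a cycle $c\in\xi$ and a list $\mathcal F$ of cubes, with radii in $[\ell,\lambda]$, that covers its support. The *cost* of a list is the sum of its squared radii. Start with a cycle and a cover of cost $\Psi(\ell)$. Cubes will be added to $\mathcal F$ and never removed.

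Process the points $w\in\mathcal N$ one at a time. Let $\Phi_w$ be the cost, at that time, of the cubes in $\mathcal F$ whose centres are within $4\lambda$ of $w$. If $\Phi_w>\delta\lambda^2$, call $w$ *heavy* and do nothing. Otherwise call $w$ *light* and perform the following three steps.

**Cut.** Among the cubes counted in $\Phi_w$, say that $Q(v,\rho)$ is *cut at $t$* if $|\operatorname{dist}(v,w)-t|\le3\rho$. The set of such $t$ has length at most $6\rho$. By averaging, there is a $t\in[2\lambda,3\lambda]$ for which the cut cubes $Q(v_i,\rho_i)$ satisfy
$$m:=\sum_i\rho_i\ \le\ 6\Phi_w/\lambda\ \le\ 6\delta\lambda.\tag{9}$$

Let $c'$ be the restriction of $c$ to $Q(w,t)$. Then $\partial c'=-\partial(c-c')$. So each point $u$ in the support of $\partial c'$ is within 1 of a point $u'\in\operatorname{supp}c'$, and also within 1 of a point outside $Q(w,t)$. In particular,
$$\operatorname{dist}(u,w)>t-1,\qquad t-2<\operatorname{dist}(u',w)\le t.$$
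A cube of $\mathcal F$ that contains $u'$ has radius between 1 and $\lambda$. It is therefore one of the cut cubes $Q(v_i,\rho_i)$, and $u\in Q(v_i,2\rho_i)$.

We can thus write $\partial c'=\sum_ia_i$, where the $a_i$ have disjoint supports and $a_i$ is supported in $Q(v_i,2\rho_i)$. If there are no cut cubes, then $\partial c'=0$ and the sums below are empty.

**Fill.** Lift $Q(w,7\lambda)$ to $\mathbb R^3$, so that $c'\in R^2$ and $a_i\in R$. The sum $\sum_ia_i$ is neutral by Lemma 4(1). By (5), $\chi(a_i)\in A(v_i,6\rho_i)$ for each charge map $\chi$.

The list $(v_i,6\rho_i)$ is an $(\ell,8\lambda)$-configuration. By hypothesis, $a_I=\sum_{i\in I}a_i$ is neutral for each of its 16-clusters $I$.

Put $m_I=\sum_{i\in I}\rho_i$, and let $v_I$ be one of the centres in $I$. By (6), $\operatorname{diam}I\le192m_I$, so $a_I$ is supported in $Q(v_I,200m_I)$. Lemma 4(3) gives $e_I$ with
$$\partial e_I=a_I,\qquad\operatorname{supp}e_I\subset Q_I:=Q(v_I,1400m_I).$$
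If $a_I=0$, take $e_I=0$.

**Replace.** The element $c'-\sum_Ie_I$ is a cycle in $R^2$. It is a boundary by Lemma 4(2), and so is its image on the torus. Replace $c$ by
$$c-c'+\sum_Ie_I\ \in\ \xi,$$
and add the cubes $Q_I$ to $\mathcal F$. By (9), their radii lie in $[\ell,\lambda]$.

This operation has three properties.

* **(a)** The cost grows by at most $(1400m)^2\le8400^2\delta\,\Phi_w\le\Phi_w/(2B)$.
* **(b)** Each new point of the support lies in $Q(w,4\lambda)$ and within $\eta$ of the previous support.
* **(c)** After the operation, the support is at distance at least $2\lambda-\eta$ from $w$.

Property (a) follows from (9). For (b) and (c), suppose $e_I\ne0$. Then $m\ge1$, and $Q_I$ meets the support of $\partial c'$. So every point of $\operatorname{supp}e_I$ is within $2800m+1$ of $\operatorname{supp}c'$, and at distance more than $t-1-2800m$ from $w$. By (9), $2800m+1\le2801m\le\eta$. The rest of the new cycle is $c-c'$, which lies outside $Q(w,t)$. This proves (b) and (c).

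**The final support.** Let $w$ be light, and follow the quantity $\min(2\lambda,\operatorname{dist}(w,\operatorname{supp}c))$. By (c), it is at least $2\lambda-\eta$ just after $w$ is processed. By (b), a later operation at $w'$ lowers it by at most $\eta$, and only if $\operatorname{dist}(w,w')\le6\lambda$. There are at most $B-1$ such points $w'$. So its final value is at least $2\lambda-B\eta>\lambda$.

The final cycle therefore misses $Q(w,\lambda)$ for every light $w$. It is covered by the cubes $Q(w,\lambda)$ with $w$ heavy.

**The number of heavy points.** Let $\Phi^*$ be the final cost of $\mathcal F$. Each cube contributes to at most $B$ of the numbers $\Phi_w$, so $\sum_w\Phi_w\le B\Phi^*$. By (a), $\Phi^*\le\Psi(\ell)+\Phi^*/2$, and so $\Phi^*\le2\Psi(\ell)$. Hence
$$\Psi(\lambda)\ \le\ \lambda^2\cdot\#\{\text{heavy }w\}\ \le\ \delta^{-1}\sum_w\Phi_w\ \le\ 2B\delta^{-1}\Psi(\ell)\ \le\ C_1\Psi(\ell).\qquad∎$$

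The constant $C_1$ does not depend on $p$, $F$ or $r$. This lets us choose the ratio $\lambda/\ell$ first and the code afterwards.

## 5. Proofs of the theorems

### Proof of Theorem 1

**Distance.** Choose a power $b$ of $p$ with $b^\varepsilon\ge C_1$. Take the pair given by Lemma 7 with $\kappa=16b$, over a finite field $F$, and form its product code.

By Lemma 8, $S_{16}(q,8bq)$ holds for $q=1,b,b^2,\dots$. Proposition 9 then gives $\Psi(\lambda)\le C_1\Psi(q)$ whenever $q\le\lambda\le\min(bq,L/30)$. If $L\ge30$, at most $1+\log_bL$ such steps lead from scale 1 to scale $L/30$. By (8),
$$(L/30)^2\ \le\ \Psi(L/30)\ \le\ C_1^{\,1+\log_bL}\,\Psi(1)\ \le\ C_1L^\varepsilon\,\Psi(1).$$
This holds for every nonzero class $\xi$. Therefore, for every finite-index subgroup $\Lambda\subset\Gamma$,
$$d\ \ge\ 10^{-19}L^{2-\varepsilon}.\tag{10}$$
For $L<30$ this bound is trivial.

**Dimension.** Let $\Lambda=L\mathbb Z^3$, with $L$ a power of $p$. Eliminating $x$ and $y$ gives
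$$F[G]/(f,g)=F[z]\big/\big((\alpha-1)^L,\ (\beta-1)^L,\ (z^r-1)^L\big).$$
By (2),
$$k=2L\deg\gcd(\alpha-1,\ \beta-1,\ z^r-1).\tag{11}$$
The gcd is divisible by $z-1$, so $2L\le k\le2rL$.

**Passing from $F$ to $\mathbb F_p$.** Put $N=|F|-1$. The algebra $\mathbb F_p[\mathbb Z/N]$ is semisimple and maps onto $F$, so it is isomorphic to $F\times F'$ for some algebra $F'$. Hence
$$\mathbb F_p[\mathbb Z/N\times G]\ \cong\ F[G]\times F'[G].$$
Consider the two-block code over $\mathbb F_p$ defined by $\tilde f=(f,1)$ and $\tilde g=(g,1)$. Its checks have weight at most $2N(r+2)$.

In the second factor, every cycle is a boundary. So a cycle of the new code that is not a boundary projects to such a cycle over $F$, and the projection does not increase weight. Thus (10) still holds, and $k$ is multiplied by $[F:\mathbb F_p]$.

Finally, assign the qudits at $(i,j,l/r)$ to the site $(i,j,\lfloor l/r\rfloor)$. Each site then has $2Nr$ qudits. The generators are invariant under $\mathbb Z^3$, do not depend on $L$, and each acts within a unit cube. ∎

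### Proof of Theorem 2

**Lower bound.** We prove it for every finite-index subgroup $\Lambda\subset\mathbb Z^3$. Put $P=C_1^{\,3+\log_2\log_2p}$. We claim that, for every power $q\geq1$ of $p$,
$$\Psi(\lambda)\le P\,\Psi(q)\qquad\text{whenever }q\le\lambda\le\min(pq,L/30).\tag{12}$$

If $p\le10^8$, this follows from (8). Otherwise put
$$\ell_j=\min\big(16\cdot2^{2^j},\ p/176\big)\qquad(j\ge0).$$
Then $\ell_0=32$, and $\ell_J=p/176$ for $J=\lceil\log_2\log_2p\rceil$. Also $16\ell_{j+1}\le\min(\ell_j^2,\,p/11)$. Lemma 6 gives $S_8(\ell_j,16\ell_{j+1})$, and Lemma 8 then gives $S_{16}(q\ell_j,8q\ell_{j+1})$.

Pass through the scales
$$q,\ q\ell_0,\ q\ell_1,\ \dots,\ q\ell_J,\ pq,$$
stopping at $\lambda$. Each step multiplies $\Psi$ by at most $C_1$. For the first and last steps of the list this follows from (8), and for the others from Proposition 9. There are at most $J+2$ steps, which proves (12).

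Iterating (12) as in the previous proof gives
$$d\ \ge\ \frac{L^{2-\log_pP}}{900P}.$$
There is an absolute constant $C$ with $900P\le(\ln p)^C$ for all $p\ge5$. The stated bound follows.

**Dimension.** Let $\Lambda=L\mathbb Z^3$ with $L=p^m$. For the weight-six code, (11) gives $k=2L$. For the cubic code, eliminate $x$ and use (3). Since taking $L$-th powers is additive,
$$F[G]/(f,g)\cong F[U,V]/(UV,\,U^L,\,V^L).$$
This algebra has dimension $2L-1$, so $k=4L-2$.

**Upper bound.** For the weight-six code with $L=p^m$, we have $f^L=0$ in $\mathbb F_p[G]$. So $(f^{L-1},0)$ is a cycle. It is not a boundary, because setting $y=z=1$ kills $g$ but sends $f^{L-1}$ to the nonzero element $(x-1)^{L-1}$ of $\mathbb F_p[x]/(x^L-1)$.

The polynomial $f^{p-1}$ has at most $p(p+1)/2$ terms, and $f^{L-1}=\prod_{j<m}(f^{p-1})^{p^j}$. Hence
$$d\le\big(p(p+1)/2\big)^m\le(3p^2/5)^m=L^{2-\ln(5/3)/\ln p}.\qquad∎$$

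### Proof of Theorem 3

For an integer $D\ge2$, let $\Lambda$ be the kernel of the surjection
$$\Gamma\to\mathbb Z/D^3,\qquad(i,j,l/r)\mapsto l+Di+D^2j.$$
Suppose an element of $\Lambda$ has $|i|,|j|,|l|<D$. Reducing modulo $D$, $D^2$ and $D^3$ in turn gives $l=i=j=0$. Hence $L\ge D/r$.

For the binary family, use the code from the proof of Theorem 1 with $p=2$, and let $D$ range over the powers of 2. The integer $N$ is odd, so $\mathbb Z/N\times\mathbb Z/D^3$ is cyclic. We obtain binary generalized bicycle codes of length $n=2ND^3$, with $k\ge2$ and check weight at most $2N(r+2)$. Since $N$ and $r$ are fixed, (10) gives $d=\Omega(n^{(2-\varepsilon)/3})$.

For the explicit family, use the weight-six code, so that $r=1$, $z=X$, $x=X^D$ and $y=X^{D^2}$. Here $n=2D^3$ and $L\ge D$. The lower bound of Theorem 2 was proved for every $\Lambda$, and it gives the claim once $C\ln\ln p/\ln p\le3\varepsilon$. ∎
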